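\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\def\EE{\mathbb E}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\HH{\mathbb H}
\def\VV{\mathbb V}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cB{\mathcal B}
\def\cI{\mathcal I}
\def\dv{\operatorname{div}}
\def\Ent{\operatorname{Ent}}

\begin{document}
\title{\Large\bf Hydrodynamic Limit and Large Deviations for $\nabla\phi$ Interface Models with Non-Convex Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{145mm}
{\bf Abstract.} We study the Langevin dynamics of the Ginzburg-Landau $\nabla\phi$ interface model for a finite range potential that satisfies only coercivity and growth conditions. Combining the variational approach with a Khasminskii discretization in space and time, we show that the rescaled interface converges strongly to the gradient flow of the total surface tension, and we prove the corresponding large deviation principle. The results hold in every dimension and at every temperature, with or without conservation of volume. They require neither convexity of the potential, nor strict convexity of the surface tension, nor uniqueness of the Gibbs measure with a given tilt. They apply in particular to double-well potentials and to the Biskup-Koteck\'y model at its point of phase coexistence.

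\vspace{3mm}
{\bf Keywords:} Interface model; Non-convex potential; Hydrodynamic limit; Averaging principle; Large deviations; Surface tension.
\end{minipage}
\end{center}

\section{Introduction}

The Ginzburg-Landau $\nabla\phi$ model is a basic model for the random surface that separates two phases. The surface is the graph of a real function $\phi$ on a lattice, and its energy depends only on the discrete gradient of $\phi$. Vertical translations cost no energy, so the equilibrium states have long range correlations and the large scale shape moves slowly. We refer to \cite{Fu,Sh} for background.

On the discrete torus $\Gamma_N=(\ZZ/N\ZZ)^d$ we consider the Langevin dynamics
\begin{equation}\label{micro}
d\phi_t=-K\,\partial H_N(\phi_t)\,dt+\sqrt2\,K^{1/2}dB_t,
\qquad H_N(\phi)=\sum_{x\in\Gamma_N}V\big((\nabla\phi)_x\big).
\end{equation}
Here $(\nabla\phi)_x$ collects finitely many discrete gradients near $x$, $\partial H_N$ is the gradient of $H_N$ in $\RR^{\Gamma_N}$, and $B$ is a standard Brownian motion in $\RR^{\Gamma_N}$. The matrix $K$ is the $m$-th power of the negative lattice Laplacian, with $m\in\{0,1\}$. The usual dynamics is the case $m=0$. For $m=1$ the volume under the surface is conserved.

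System (\ref{micro}) has two time-scales. The local gradients move in times of order one, whereas the macroscopic profile needs times of order $N^{2+2m}$. One therefore expects an averaging principle: the profile $h^N_t(\theta)=N^{-1}\phi_{N^{2+2m}t}(\lfloor N\theta\rfloor)$ should converge to the solution of
\begin{equation}\label{macro}
\partial_t h=(-\Delta)^m\dv D\sigma(\nabla h),
\end{equation}
where the surface tension $\sigma(u)$ is the free energy per site of a surface with tilt $u$.

For $m=0$ and uniformly convex nearest neighbour potentials with bounded second derivative, this is the theorem of Funaki and Spohn \cite{FS}. For the same potentials, Funaki and Nishikawa \cite{FN} proved the dynamical large deviation principle, and Nishikawa treated the conservative dynamics \cite{N1} and Dirichlet boundary conditions \cite{N2}. More recently, Armstrong and Dario \cite{AD} obtained a rate of convergence by homogenization methods, and Dario \cite{Da} extended their approach to a class of degenerate convex potentials. In these works convexity makes the drift monotone, so that two solutions driven by the same noise can be compared.

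Much less is known without convexity. Strict convexity of $\sigma$ has been proved in perturbative regimes \cite{AKM,CD,CDM}, and Cotar and Deuschel \cite{CD} proved uniqueness of the ergodic Gibbs measure with given tilt at high temperature. Deuschel, Nishikawa and Vignaud \cite{DNV} derived the hydrodynamic limit in that high temperature regime, and theirs is the closest earlier result. On the other hand, Biskup and Koteck\'y \cite{BK} found non-convex potentials with two ergodic Gibbs measures of the same tilt. A proof that relies on uniqueness cannot cover such potentials. As far as we know, the validity of (\ref{macro}) for general non-convex potentials has remained open since \cite{FS}.

We solve this problem for every $C^2$ finite range potential that satisfies the coercivity and growth conditions of Hypothesis \ref{hyp}. Assuming only that the initial profiles converge in mean square, we prove
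\begin{equation}\label{intro-result}
\EE\Big(\sup_{t\in[0,T]}\|h^N_t-h_t\|_{H^{-m}}^2\Big)\to0\qquad\text{as }N\to\infty.
\end{equation}
We also prove the large deviation principle in $C([0,T];H^{-m})$. The results are qualitative: we do not obtain rates such as those of \cite{AD,Da} for convex potentials.

Our starting point is the proof of the averaging principle for slow-fast McKean-Vlasov SPDEs by Hong, Li and Liu \cite{HLL}. They apply It\^o's formula to the squared distance from the averaged solution in a Gelfand triple, and discard the leading term by monotonicity. They then average the remaining term by freezing the slow variable on short intervals, following Khasminskii \cite{Kh}. The only time regularity they need is an integrated increment estimate, which holds for initial values in the pivot space.

In our problem the drift is not monotone, and the frozen system may have many equilibria. We therefore take these steps in the opposite order. We first freeze the macroscopic tilt on space-time blocks and average the leading term itself. We then show that the averaged term has the sign required by monotonicity under \emph{every} Gibbs measure that can occur (Theorem \ref{th1}). There is thus no need to know which Gibbs measure the dynamics selects, and no two-block estimate is used.

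Several other ingredients are borrowed. The $L^2$ comparison for this model and the identities (\ref{stress}) and (\ref{virial}) are due to Funaki and Spohn \cite{FS} in the convex case. Local equilibrium comes from the entropy method of Guo, Papanicolaou and Varadhan \cite{GPV,KiL}. Rezakhanlou \cite{Re} showed, for Ginzburg-Landau spin systems, that phase transitions need not obstruct a hydrodynamic limit. Existence and convexity of $\sigma$, and the gluing of boundary conditions, are known in closely related settings \cite{FS,KoL,Sh}; we include proofs under our assumptions. Comparison with smooth functions is in the spirit of the Minty-Browder argument and of Evans' test function method \cite{Ev}.

Section 2 contains the framework and the statements. Section 3 deals with the equilibrium theory and Section 4 with the dynamics. Section 5 gives examples.

\section{Main Results}

Fix $d\ge1$ and a finite set $A\subset\ZZ^d$ containing $0$. Let $\mathcal Z=(\RR^d)^A$, with elements $\zeta=(\zeta(y))_{y\in A}$. A vector $\xi\in\RR^d$ is also regarded as the element of $\mathcal Z$ whose entries all equal $\xi$. For a lattice function $\phi$ and an $\RR^d$-valued lattice field $\eta$ we write
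$$
\nabla\phi(x)=\big(\phi(x+e_i)-\phi(x)\big)_{i=1}^d\in\RR^d,\qquad
\eta_x=\big(\eta(x+y)\big)_{y\in A}\in\mathcal Z .
$$

\begin{hypothesis}\label{hyp}
The potential $V$ belongs to $C^2(\mathcal Z)$, and there are constants $p\ge2$ and $c_1,c_2>0$ such that for all $\zeta\in\mathcal Z$:
\begin{enumerate}
\item[$({\bf A1})$] (Coercivity) $\quad DV(\zeta)\cdot\zeta\ge c_1|\zeta|^p-c_2$.
\item[$({\bf A2})$] (Growth) $\quad|DV(\zeta)|\le c_2(1+|\zeta|^{p-1})$ and $|D^2V(\zeta)|\le c_2(1+|\zeta|^p)$.
\end{enumerate}
\end{hypothesis}

\begin{Rem}
(i) No monotonicity, symmetry or smallness is assumed. If $V$ satisfies Hypothesis \ref{hyp}, so does $\beta V$ for every $\beta>0$. Hence all temperatures are covered.

(ii) Integration along rays gives, for some $c,C>0$,
\begin{equation}\label{Vgrowth}
c|\zeta|^p-C\le V(\zeta)\le C(1+|\zeta|^p).
\end{equation}
\end{Rem}

Let $Q_\ell=\{-\ell,\dots,\ell\}^d$ and $A'=A+\{0,e_1,\dots,e_d\}$. Fix an integer $r_0$ with $A'-A'\subset Q_{r_0}$. For a finite set $\Lambda\subset\ZZ^d$, the set $\Lambda^+=\Lambda-A'$ consists of those $x$ for which $(\nabla\phi)_x$ involves a site of $\Lambda$. For $\psi:\ZZ^d\to\RR$ put
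$$
H_\Lambda(\psi)=\sum_{x\in\Lambda^+}V\big((\nabla\psi)_x\big),\qquad
F_\Lambda(\psi)=-\log\int_{\RR^\Lambda}e^{-H_\Lambda(\psi+w)}dw,
$$
where $w$ is extended by zero outside $\Lambda$. With $\psi_u(x)=u\cdot x$, the surface tension is
\begin{equation}\label{sigma}
\sigma(u)=\lim_{\ell\to\infty}\sigma_\ell(u),\qquad \sigma_\ell(u)=|Q_\ell|^{-1}F_{Q_\ell}(\psi_u).
\end{equation}

Let $\mathcal X$ be the space of gradient fields $\eta=\nabla\phi$ on $\ZZ^d$, with the product topology and the shifts $\tau_x\eta=\eta(x+\cdot)$. For a function $\varphi$ on $\mathcal X$ set
$$
\partial_x\varphi(\eta)=\frac{d}{ds}\varphi(\eta+s\nabla{\bf 1}_x)\Big|_{s=0},\qquad
b_x(\eta)=\sum_{z\in\ZZ^d}DV(\eta_z)\cdot(\nabla{\bf 1}_x)_z .
$$
Let $\mathscr D$ be the class of functions $\varphi(\eta)=\varphi_0(\eta|_{Q_r})$ with $r\ge r_0$ and $\varphi_0\in C_c^\infty((\RR^d)^{Q_r})$. For $\varphi\in\mathscr D$ the function $\partial_0\varphi-\varphi b_0$ is bounded and continuous.

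\begin{definition}
We denote by $\mathscr G$ the set of shift invariant probability measures $\nu$ on $\mathcal X$ such that $\int|\eta(0)|^pd\nu<\infty$ and
\begin{equation}\label{ibp}
\int(\partial_0\varphi-\varphi b_0)\,d\nu=0\qquad\text{for all }\varphi\in\mathscr D.
\end{equation}
The tilt of $\nu\in\mathscr G$ is the random vector $u=\EE_\nu[\eta(0)|\cI]$, where $\cI$ is the shift invariant $\sigma$-field.
\end{definition}

Condition (\ref{ibp}) is the infinitesimal form of the Gibbs property. For $\xi\in\RR^d$ and $\zeta\in\mathcal Z$ define
\begin{equation}\label{G}
G_\xi(\zeta)=DV(\zeta)\cdot(\zeta-\xi)-D\sigma(\xi)\cdot(\zeta(0)-\xi)-1 .
\end{equation}
This is the expression that It\^o's formula will produce, the constant being the It\^o correction. Our first result shows that it is well defined and non-negative on average.

\begin{theorem}\label{th1}
Assume Hypothesis \ref{hyp}.

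(i) The limit (\ref{sigma}) exists. The function $\sigma$ is convex and of class $C^1$, and
\begin{equation}\label{sgrowth}
D\sigma(u)\cdot u\ge c|u|^p-C,\qquad |D\sigma(u)|\le C(1+|u|^{p-1}).
\end{equation}

(ii) For every $\nu\in\mathscr G$, with tilt $u$, and every $\xi\in\RR^d$,
\begin{equation}\label{avmon}
\EE_\nu\,G_\xi(\eta_0)=\EE_\nu\big[(D\sigma(u)-D\sigma(\xi))\cdot(u-\xi)\big]\ge0 .
\end{equation}
\end{theorem}

We now turn to the dynamics. The spatial mean of $h^N$ does not enter the drift. It is constant if $m=1$, and it moves as a Brownian motion of variance $2N^{-d}t$ if $m=0$. We subtract it and work with functions of mean zero.

Let $\TT^d=\RR^d/\ZZ^d$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\TT^d)$, and $L^2_0$ for the subspace of functions of mean zero. Put $J=(-\Delta)^{-m/2}$. Let $\HH$ be the completion of $L_0^2$ for the norm $\|w\|_\HH=\|Jw\|$, and let $\VV=W^{1,p}(\TT^d)\cap L^2_0$. Then $\VV\subset\HH\subset\VV^*$ is a Gelfand triple. We write $p'=p/(p-1)$.

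Let $\HH_N\subset L_0^2$ consist of the functions that are constant on each cell $x/N+[0,1/N)^d$, and let $P_N$ be the orthogonal projection onto $\HH_N$. Set
$$
\nabla_Nw(\theta)=N\big(w(\theta+e_i/N)-w(\theta)\big)_{i=1}^d,\qquad
\nabla_N^Aw(\theta)=\big(\nabla_Nw(\theta+y/N)\big)_{y\in A},
$$
as well as $\dv_N=-\nabla_N^*$ and $\Delta_N=\dv_N\nabla_N$. On $\HH_N$ define $J_N=(-\Delta_N)^{-m/2}$ and the map $\mathcal A_N:\HH_N\to\HH_N$ given by
$$
\langle\mathcal A_N(h),w\rangle=-\int_{\TT^d}DV(\nabla_N^Ah)\cdot\nabla_N^Aw\,d\theta,\qquad w\in\HH_N.
$$

Fix $T>0$, and let $\cB_R$ be the closed ball of radius $R\ge0$ in $L^2(0,T;L_0^2)$. Let $W$ be a cylindrical Wiener process in $L_0^2$ on a filtered probability space $(\Omega,\mathscr F,(\mathscr F_t),\mathbb P)$. Given a predictable $\cB_R$-valued control $f^N$ and an $\mathscr F_0$-measurable initial value $h_0^N\in\HH_N$, consider
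\begin{equation}\label{sde}
dh_t^N=J_N^{-2}\mathcal A_N(h_t^N)\,dt+J_N^{-1}P_Nf^N_t\,dt+\sqrt2\,N^{-d/2}J_N^{-1}P_N\,dW_t .
\end{equation}
For $f^N=0$ this is (\ref{micro}) in macroscopic variables. The coefficients are locally Lipschitz and $({\bf A1})$ excludes explosion, so there is a unique strong solution.

\begin{definition}
Let $h_0\in\HH$ and $f\in L^2(0,T;L_0^2)$. A solution of the averaged equation
\begin{equation}\label{aveq}
\partial_th=(-\Delta)^m\dv D\sigma(\nabla h)+(-\Delta)^{m/2}f
\end{equation}
with initial value $h_0$ is a function $h\in C([0,T];\HH)\cap L^p(0,T;\VV)$ such that, for all $w\in\VV$ and $t\le T$,
$$
\langle Jh_t,Jw\rangle=\langle Jh_0,Jw\rangle-\int_0^t\!\!\int_{\TT^d}D\sigma(\nabla h_s)\cdot\nabla w\,d\theta ds+\int_0^t\langle f_s,Jw\rangle ds.
$$
\end{definition}

By Theorem \ref{th1}(i), the operator in (\ref{aveq}) is hemicontinuous, monotone and coercive, with growth of order $p-1$. Hence there is a unique solution, and the chain rule for $\|\cdot\|_\HH^2$ holds \cite[Theorems 4.2.4 and 4.2.5]{LR}. We fix $h_0\in\HH$ and denote this solution by $\cS(f)$.

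\begin{theorem}\label{th2}
Assume Hypothesis \ref{hyp}, let $m\in\{0,1\}$, and suppose that $\EE\|h_0^N-h_0\|_\HH^2\to0$. Then for every $R\ge0$ and every sequence of predictable $\cB_R$-valued controls $f^N$,
$$
\lim_{N\to\infty}\EE\Big(\sup_{t\in[0,T]}\|h_t^N-\cS(f^N)_t\|_\HH^2\Big)=0 .
$$
In particular, the case $f^N=0$ gives the hydrodynamic limit (\ref{intro-result}) with $h=\cS(0)$.
\end{theorem}

\begin{theorem}\label{th3}
Assume Hypothesis \ref{hyp}, let $m\in\{0,1\}$ and $f^N=0$, and let $h_0^N$ be deterministic with $h_0^N\to h_0$ in $\HH$. Then $(h^N)$ satisfies the large deviation principle in $C([0,T];\HH)$ with speed $N^d$ and good rate function
$$
I(h)=\frac14\int_0^T\big\|\partial_th-(-\Delta)^m\dv D\sigma(\nabla h)\big\|_\HH^2\,dt
$$
if $h=\cS(f)$ for some $f\in L^2(0,T;L_0^2)$, and $I(h)=\infty$ otherwise.
\end{theorem}

Below, $c$ and $C$ are positive constants whose values may vary. They never depend on $N$ or on the choice of a control in $\cB_R$.

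\section{Proof of Averaged monotonicity}

This section proves Theorem \ref{th1}. The main point is that the free energy per site depends on the boundary condition only through its tilt.

Let $\gamma_\Lambda^\psi$ be the probability measure on $\RR^\Lambda$ with density proportional to $e^{-H_\Lambda(\psi+w)}$. For finite $\Xi\subset\ZZ^d$ put
$$
\cE_\Xi(\psi)=\sum_{x\in\Xi}\big(1+|(\nabla\psi)_x|^p\big).
$$
Note that $\Lambda\subset\Lambda^+$ and $|\Lambda^+|\le C|\Lambda|$. The number $F_\Lambda(\psi)$ depends only on the values of $\psi$ in $(\Lambda+Q_{r_0})\setminus\Lambda$, and it is unchanged when a constant is added to $\psi$. It is additive over sets whose mutual distance in the maximum norm exceeds $r_0$.

\begin{lemma}\label{l-bounds}
For all finite $\Lambda$, all $\psi$ and all $u\in\RR^d$,
\begin{gather}
-C|\Lambda|\le F_\Lambda(\psi)\le C\cE_{\Lambda^+}(\psi),\qquad F_\Lambda(\psi_u)\ge(c|u|^p-C)|\Lambda|,\label{Fbound}\\
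\int\cE_{\Lambda^+}(\psi+w)\,\gamma_\Lambda^\psi(dw)\le C\cE_{\Lambda^+}(\psi).\label{moment}
\end{gather}
\end{lemma}

\begin{proof}
Restricting the integral to $w\in[0,1]^\Lambda$ gives the upper bound on $F_\Lambda$. The linear map $w\mapsto(w(x+e_1)-w(x))_{x\in\Lambda}$ is triangular with determinant $\pm1$. Therefore (\ref{Vgrowth}) gives
\begin{equation}\label{halfH}
\int_{\RR^\Lambda}e^{-sH_\Lambda(\psi+w)}dw\le e^{C|\Lambda|},\qquad s\in\{\tfrac12,1\}.
\end{equation}
The case $s=1$ is the first lower bound.

Since $\sum_{x\in\Lambda^+}\nabla w(x)=0$, convexity of $|\cdot|^p$ shows that $H_\Lambda(\psi_u+w)\ge(c|u|^p-C)|\Lambda|$ for all $w$. We use this for one half of $H_\Lambda$ and (\ref{halfH}) for the other half, and obtain the second lower bound.

Finally, Jensen's inequality and (\ref{halfH}) give
$$
\frac12\int H_\Lambda(\psi+w)\,\gamma_\Lambda^\psi(dw)\le\log\int e^{H_\Lambda(\psi+w)/2}\,\gamma_\Lambda^\psi(dw)\le C|\Lambda|+F_\Lambda(\psi).
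$$
Together with (\ref{Vgrowth}), this proves (\ref{moment}).
\end{proof}

\begin{lemma}\label{l-glue}
Let $\Lambda'\subset\Lambda$ and $\Xi=(\Lambda\setminus\Lambda')^+$. Then
$$
F_\Lambda(\psi)\le F_{\Lambda'}(\psi)+C\,\cE_\Xi(\psi)^{1/p}\,\cE_{\Lambda^+}(\psi)^{1/p'} .
$$
\end{lemma}

\begin{proof}
Let $w'\in\RR^{\Lambda'}$ and $w''\in[0,1]^{\Lambda\setminus\Lambda'}$. We have $\Lambda^+=(\Lambda')^+\cup\Xi$. Terms with $x\notin\Xi$ do not involve $w''$, and terms with $x\notin(\Lambda')^+$ do not involve $w'$. Hence, by $({\bf A2})$ and (\ref{Vgrowth}),
$$
H_\Lambda(\psi+w'+w'')\le H_{\Lambda'}(\psi+w')+Y(w'),
$$
where
$$
Y(w')=C\cE_\Xi(\psi)+C\sum_{x\in\Xi\cap(\Lambda')^+}|(\nabla(\psi+w'))_x|^{p-1}.
$$
Integration and Jensen's inequality give $F_\Lambda(\psi)\le F_{\Lambda'}(\psi)+\int Yd\gamma_{\Lambda'}^\psi$. By H\"older's inequality and (\ref{moment}), the last integral is at most $C\cE_\Xi(\psi)+C|\Xi|^{1/p}\cE_{\Lambda^+}(\psi)^{1/p'}$. It remains to note that $|\Xi|\le\cE_\Xi(\psi)\le\cE_{\Lambda^+}(\psi)$.
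\end{proof}

\begin{lemma}\label{l-bc}
The limit (\ref{sigma}) exists. Moreover, suppose that $\psi:\ZZ^d\to\RR$ and $u\in\RR^d$ satisfy:
\begin{enumerate}
\item[(a)] $1+|(\nabla\psi)_x|^p\le a(x)$ for a function $a$ whose averages over $Q_\ell$ have a finite limit;
\item[(b)] $\ell^{-d-p}\min_{s\in\RR}\sum_{x\in Q_\ell}|\psi(x)-\psi_u(x)-s|^p\to0$ as $\ell\to\infty$.
\end{enumerate}
Then $|Q_\ell|^{-1}F_{Q_\ell}(\psi)\to\sigma(u)$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $u$ and $a$. Consider the array of cubes
\begin{equation}\label{array}
Q_\ell+(2\ell+1+r_0)k,\qquad k\in\ZZ^d .
\end{equation}
Apply Lemma \ref{l-glue} to $\psi_u$, with $\Lambda=Q_n$ and with $\Lambda'$ the union of the cubes of the array that lie in $Q_n$. As $n\to\infty$ these cubes cover a fraction $1-O(1/\ell)$ of $Q_n$. By additivity and (\ref{Fbound}),
$$
\limsup_{n\to\infty}\sigma_n(u)\le\sigma_\ell(u)+C\ell^{-1/p}.
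$$
Taking the lower limit in $\ell$ proves that (\ref{sigma}) exists.

For the second claim, fix $\delta\in(0,1/2)$ and put $\ell'=\lfloor(1-\delta)\ell\rfloor$. For large $\ell$ choose $\kappa:\ZZ^d\to[0,1]$ with $\kappa=1$ on $Q_{\ell'+r_0}$, $\kappa=0$ outside $Q_\ell$, and $|\nabla\kappa|\le C/(\delta\ell)$. Let $s_\ell$ be the minimizer in (b) for the cube $Q_{2\ell}$. Let $(\psi^1,\psi^2)$ be the pair $(\psi-s_\ell,\psi_u)$ in either order, and set $\tilde\psi=\psi^1+\kappa(\psi^2-\psi^1)$. Then
$$
F_{Q_\ell}(\tilde\psi)=F_{Q_\ell}(\psi^1),\qquad F_{Q_{\ell'}}(\tilde\psi)=F_{Q_{\ell'}}(\psi^2),
$$
and
$$
1+|(\nabla\tilde\psi)_x|^p\le Ca(x)+C(\delta\ell)^{-p}\sum_{y\in x+A'}|\psi^2(y)-\psi^1(y)|^p .
$$
By (b), the sum of the last term over $x\in Q_\ell^+$ is $o(\ell^d)$. The set $\Xi=(Q_\ell\setminus Q_{\ell'})^+$ lies in $Q_{\ell+r_0}\setminus Q_{\ell'-r_0}$. Thus (a) gives
$$
\cE_\Xi(\tilde\psi)\le(C\delta+o(1))|Q_\ell|,\qquad\cE_{Q_\ell^+}(\tilde\psi)\le(C+o(1))|Q_\ell|,
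$$
with $C$ independent of $\delta$. Lemma \ref{l-glue} and (\ref{Fbound}) now yield
$$
|Q_\ell|^{-1}F_{Q_\ell}(\psi^1)\le|Q_{\ell'}|^{-1}F_{Q_{\ell'}}(\psi^2)+C\delta^{1/p}+o(1).
$$
Let $\ell\to\infty$ and then $\delta\to0$. The first order of the pair shows that the upper limit of $|Q_\ell|^{-1}F_{Q_\ell}(\psi)$ is at most $\sigma(u)$. Since $\ell'$ takes every large integer value, the second order shows that the lower limit is at least $\sigma(u)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th1}.}
{\bf Step 1.} We prove (i). Let $u\in\RR^d$, $z\in\RR^d\setminus\{0\}$ and $L>\ell$. The function
$$
\psi(x)=u\cdot x+\operatorname{dist}(z\cdot x,2L\ZZ)
$$
is affine on parallel slabs of width $L/|z|$, with slopes alternating between $u+z$ and $u-z$. It satisfies (a) and (b) of Lemma \ref{l-bc}.

Let $\Lambda'$ be the union of those cubes (\ref{array}) that lie in $Q_n$ and whose $r_0$-neighbourhood lies in one slab. As $n\to\infty$, the cubes of each of the two slopes cover a fraction $\frac12+O(1/\ell+\ell/L)$ of $Q_n$. Lemmas \ref{l-glue} and \ref{l-bc} give
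$$
\sigma(u)\le\tfrac12\sigma_\ell(u+z)+\tfrac12\sigma_\ell(u-z)+C_{u,z}(1/\ell+\ell/L)^{1/p}.
$$
Letting $L\to\infty$ and then $\ell\to\infty$ shows that $\sigma$ is midpoint convex. By (\ref{Fbound}),
\begin{equation}\label{sbound}
c|u|^p-C\le\sigma(u)\le C(1+|u|^p).
\end{equation}
So $\sigma$ is locally bounded, and hence convex.

For every $\psi$ and every $\xi\in\RR^d$, Jensen's inequality gives
\begin{equation}\label{jensen}
F_\Lambda(\psi+\psi_\xi)-F_\Lambda(\psi)\le\int\big[H_\Lambda(\psi+w+\psi_\xi)-H_\Lambda(\psi+w)\big]\gamma_\Lambda^\psi(dw).
\end{equation}
Take $\psi=\psi_u$ and add the inequalities for $\xi$ and $-\xi$. By the bound on $D^2V$ and (\ref{moment}),
$$
\sigma(u+\xi)+\sigma(u-\xi)-2\sigma(u)\le C(1+|u|^p)|\xi|^2,\qquad|\xi|\le1 .
$$
A convex function with this property is differentiable everywhere, and therefore of class $C^1$. The bounds (\ref{sgrowth}) follow from convexity and (\ref{sbound}).

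\medskip
{\bf Step 2.} Let $\nu\in\mathscr G$. We identify its conditional laws. Since $b_0\in L^{p'}(\nu)$, a cutoff extends (\ref{ibp}) to all smooth functions of finitely many $\eta(y)$ with bounded gradient. By shift invariance, (\ref{ibp}) also holds at every site $x$.

Fix a finite $\Lambda$ and write $\eta=\nabla\phi$, with $\phi=0$ at some site outside $\Lambda$. For $x\in\Lambda$, $\partial_x$ is then the derivative in $\phi(x)$, and $b_x=\partial_xH_\Lambda$. Test (\ref{ibp}) with products $\varphi_1(\phi|_\Lambda)\varphi_2(\phi|_{\Lambda^c})$, where $\varphi_1$ ranges over a countable family in $C_c^\infty(\RR^\Lambda)$ that is dense in $C_c^1(\RR^\Lambda)$. We find that, almost surely, the conditional law $\rho$ of $\phi|_\Lambda$ given $\phi|_{\Lambda^c}$ satisfies
$$
\partial_x\rho+\rho\,\partial_xH_\Lambda=0,\qquad x\in\Lambda,
$$
in the sense of distributions. Hence $e^{H_\Lambda}\rho$ is a multiple of Lebesgue measure. In other words, for every integrable $\Psi$,
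\begin{equation}\label{dlr}
\EE_\nu\int\Psi(\eta+\nabla w)\,\gamma_\Lambda^\phi(dw)=\EE_\nu\Psi(\eta).
\end{equation}

\medskip
{\bf Step 3.} We show that for every $\xi\in\RR^d$,
\begin{equation}\label{freeconv}
|Q_\ell|^{-1}F_{Q_\ell}(\phi+\psi_\xi)\to\sigma(u+\xi)\qquad\nu\text{-a.s. and in }L^1(\nu).
\end{equation}
Condition (a) of Lemma \ref{l-bc} holds almost surely by the ergodic theorem. To check (b), put
$$
\phi^k(x)=|Q_k|^{-1}\sum_{y\in Q_k}\phi(x+y),\qquad\chi^k=\phi-\phi^k .
$$
Each $\chi^k(x)$ is a linear function of finitely many $\eta(y)$, and $\chi^k$ is a stationary field in $L^p(\nu)$. By the mean ergodic theorem,
\begin{equation}\label{meanerg}
\nabla\phi^k(x)\to u\quad\text{in }L^p(\nu)\text{ as }k\to\infty .
\end{equation}
Write $\phi-\psi_u=\chi^k+(\phi^k-\psi_u)$ and apply the discrete Poincar\'e inequality to the second term. By the pointwise ergodic theorem, almost surely and for each $k$,
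$$
\limsup_{\ell\to\infty}\ell^{-d-p}\min_s\sum_{Q_\ell}|\phi-\psi_u-s|^p\le C\,\EE_\nu\big[|\nabla\phi^k(0)-u|^p\,\big|\,\cI\big].
$$
By (\ref{meanerg}) the left side vanishes almost surely. So Lemma \ref{l-bc} applies to $\phi+\psi_\xi$ and $u+\xi$, which gives almost sure convergence in (\ref{freeconv}). By (\ref{Fbound}) the sequence is dominated by ergodic averages of an integrable function. It is therefore uniformly integrable.

\medskip
{\bf Step 4.} We prove that
\begin{equation}\label{stress}
\EE_\nu[DV(\eta_0)\cdot\xi\,|\,\cI]=D\sigma(u)\cdot\xi,\qquad\xi\in\RR^d .
\end{equation}
Let $g\ge0$ be bounded and $\cI$-measurable. Then $g$ has a version that is unchanged when $\eta$ is modified at finitely many sites. Indeed, approximate $g$ in $L^1(\nu)$ by bounded local functions. The upper limits of their ergodic averages have this property, and a subsequence of them converges to $g$ almost surely.

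Take $\psi=\phi$ and $\Lambda=Q_\ell$ in (\ref{jensen}), multiply by $g$ and integrate. By (\ref{dlr}) and shift invariance,
$$
\EE_\nu\big[g\,\big(F_{Q_\ell}(\phi+\psi_\xi)-F_{Q_\ell}(\phi)\big)\big]\le|Q_\ell^+|\,\EE_\nu\big[g\,\big(V(\eta_0+\xi)-V(\eta_0)\big)\big].
$$
Divide by $|Q_\ell|$ and use (\ref{freeconv}). This gives
$$
\EE_\nu\big[g\,(\sigma(u+\xi)-\sigma(u))\big]\le\EE_\nu\big[g\,(V(\eta_0+\xi)-V(\eta_0))\big].
$$
Both sides vanish at $\xi=0$. By $({\bf A2})$ and (\ref{sgrowth}), both can be differentiated in $\xi$ under the expectation. Their derivatives at $\xi=0$ must then agree, which proves (\ref{stress}).

\medskip
{\bf Step 5.} Apply (\ref{ibp}) to $\varphi=\chi^k(0)$, for which $\partial_0\varphi=1-|Q_k|^{-1}$. By shift invariance,
\begin{align*}
1-|Q_k|^{-1}&=\sum_z\EE_\nu\big[\chi^k(0)\,DV(\eta_z)\cdot(\nabla{\bf 1}_0)_z\big]\\
&=\sum_z\EE_\nu\big[\chi^k(-z)\,DV(\eta_0)\cdot(\nabla{\bf 1}_{-z})_0\big]
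=\EE_\nu\big[DV(\eta_0)\cdot(\nabla\chi^k)_0\big].
\end{align*}
Since $DV(\eta_0)\in L^{p'}(\nu)$, we may use (\ref{meanerg}) to let $k\to\infty$. We obtain
\begin{equation}\label{virial}
\EE_\nu\big[DV(\eta_0)\cdot(\eta_0-u)\big]=1 .
\end{equation}
Now split $\eta_0-\xi=(\eta_0-u)+(u-\xi)$ in the first term of (\ref{G}). By (\ref{virial}), the first part cancels the constant. By (\ref{stress}), the second part has expectation $\EE_\nu[D\sigma(u)\cdot(u-\xi)]$. As $\EE_\nu\eta(0)=\EE_\nu u$, the identity in (\ref{avmon}) follows. The inequality is the monotonicity of $D\sigma$. \hfill$\Box$

\section{Proof of Hydrodynamic limit and large deviations}

Throughout this section the assumptions of Theorem \ref{th2} are in force and $N$ is large.

\subsection{A priori estimates for system (\ref{sde})}

We first compare the discrete and continuous norms. Write $\|k\|_{-1}=\|(-\Delta)^{-1/2}k\|$.

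\begin{lemma}\label{l-J}
For $w\in\HH_N$ and $k\in L_0^2$,
\begin{gather}
4\|w\|\le\|\nabla_Nw\|,\qquad c\|Jw\|\le\|J_Nw\|\le C\|Jw\|,\qquad\|J_Nw-Jw\|\le CN^{-1}\|w\|,\label{J1}\\
|\langle k,Jw\rangle|\le C\big(\|k\|_{-1}+N^{-1}\|k\|\big)\|\nabla_Nw\|.\label{J2}
\end{gather}
Moreover, $J_N^2P_Nv\to J^2v$ in $L^2$ for every trigonometric polynomial $v$ of mean zero.
\end{lemma}

\begin{proof}
For nonzero $j\in\ZZ^d\cap(-N/2,N/2]^d$, let $\omega_j(\theta)=e^{2\pi ij\cdot\theta}$ and $\omega_j^N(\theta)=\omega_j(\lfloor N\theta\rfloor/N)$. The $\omega_j^N$ form an orthonormal basis of the complexification of $\HH_N$. They are eigenfunctions of $-\Delta_N$, with eigenvalues
$$
\lambda_j=4N^2\sum_{i=1}^d\sin^2(\pi j_i/N)\in\big[16|j|^2,\,4\pi^2|j|^2\big].
$$
This gives the first inequality. We also have
$$
|\lambda_j^{-1/2}-(2\pi|j|)^{-1}|\le C/N,\qquad\|\omega_j^N-\omega_j\|\le C|j|/N.
$$

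The Fourier series of $\omega_j^N$ is supported in $j+N\ZZ^d$. These classes are disjoint, so it suffices to check the other claims of (\ref{J1}) for $w=\omega_j^N$. Every frequency in $j+N\ZZ^d$ has length at least $|j|$, and the coefficient of $\omega_j^N$ at $j$ has modulus at least $(2/\pi)^d$. Together with the bounds above, these facts give (\ref{J1}).

For $w=\sum w_j\omega_j^N$, the function $\tilde w=\sum w_j\omega_j$ satisfies $\|\nabla\tilde w\|+N\|w-\tilde w\|\le C\|\nabla_Nw\|$. This proves (\ref{J2}). Finally, for fixed $j$, the function $P_N\omega_j$ is a multiple of $\omega_j^N$ and converges to $\omega_j$, while $\lambda_j\to4\pi^2|j|^2$.
\end{proof}

The second estimate of the next lemma, and its proof, are adapted from \cite[Lemma 4.2]{HLL}. Put $t(\delta)=\lfloor t/\delta\rfloor\delta$.

\begin{lemma}\label{l-apriori}
For all $\delta\in(0,T]$,
\begin{gather}
\EE\sup_{t\le T}\|h_t^N\|_\HH^2+\EE\int_0^T\|\nabla_N^Ah_t^N\|_{L^p}^pdt\le C,\label{energy}\\
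\EE\int_0^T\|h_t^N-h_{t(\delta)}^N\|_\HH^2dt\le C\delta .\label{incr}
\end{gather}
The same bounds hold for $\cS(g)$, with $\nabla$ in place of $\nabla_N^A$, uniformly in $g\in\cB_R$.
\end{lemma}

\begin{proof}
Since $\dim\HH_N=N^d-1$, It\^o's formula gives
$$
\tfrac12d\|J_Nh^N\|^2=\big[\langle\mathcal A_N(h^N),h^N\rangle+\langle f^N,J_Nh^N\rangle+1-N^{-d}\big]dt+\sqrt2N^{-d/2}\langle J_Nh^N,dW\rangle .
$$
By $({\bf A1})$, $\langle\mathcal A_N(h),h\rangle\le c_2-c_1\|\nabla_N^Ah\|_{L^p}^p$. After localization, the Burkholder-Davis-Gundy and Young inequalities and (\ref{J1}) give (\ref{energy}).

Let $Y_s=1+\|f_s^N\|^2+\|J_Nh_s^N\|^2+\|\nabla_N^Ah_s^N\|_{L^p}^p$, so that $\EE\int_0^TY_sds\le C$. For $t\ge\delta$, apply It\^o's formula to $s\mapsto\|J_N(h_s^N-h_{t-\delta}^N)\|^2$. By $({\bf A2})$ and Young's inequality,
$$
\EE\|J_N(h_r^N-h_{t-\delta}^N)\|^2\le C\,\EE\int_{t-\delta}^t(Y_s+Y_{t-\delta})\,ds,\qquad r\in[t-\delta,t].
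$$
We use this for $r=t$ and $r=t(\delta)$ and integrate over $t\in[\delta,T]$. By Fubini's theorem the result is at most $C\delta$. The interval $[0,\delta]$ contributes at most $C\delta$ by (\ref{energy}).

For $\cS(g)$ the same computations apply without the noise, with (\ref{sgrowth}) in place of Hypothesis \ref{hyp}.
\end{proof}

For $k\in L^2(0,T;L^2_0)$ put $[k]=\sup_{t\le T}\|\int_0^tk_sds\|_{-1}$. By the Arzel\`a-Ascoli theorem and the compactness of $L^2\subset H^{-1}$, the ball $\cB_R$ is totally bounded for $[\,\cdot\,]$, and weak convergence in $\cB_R$ implies convergence for $[\,\cdot\,]$. For $\varepsilon\in(0,1]$ define a seminorm on $C([0,T];\HH)$ by
$$
\Psi_\varepsilon(w)=\sup\Big\{\Big|\int_0^t\langle k_s,Jw_s\rangle ds\Big|:\ t\le T,\ k\in\cB_{2R},\ [k]\le\varepsilon\Big\}.
$$

\begin{lemma}\label{l-weak}
We have $\EE\Psi_\varepsilon(h^N)\le C(\varepsilon+N^{-1})^{1/3}$, and $\Psi_\varepsilon(\cS(g))\le C\varepsilon^{1/3}$ for $g\in\cB_R$. Moreover, for $f,g\in\cB_R$ with $[f-g]\le\varepsilon$,
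\begin{equation}\label{Scont}
\sup_{t\le T}\|\cS(f)_t-\cS(g)_t\|_\HH^2\le C\varepsilon^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Divide $[0,T]$ into equal intervals of length $\delta$, and let $\bar h^N$ be equal to the time average of $h^N$ on each of them. The average is the best constant approximation in $L^2$. So (\ref{incr}) gives $\EE\int_0^T\|h^N-\bar h^N\|_\HH^2dt\le C\delta$.

Replace $h^N$ by $\bar h^N$ in the definition of $\Psi_\varepsilon$. On each interval, apply (\ref{J2}) to the integral of $k$ over the part of that interval lying in $[0,t]$. We get
$$
\EE\Psi_\varepsilon(h^N)\le C\delta^{1/2}+C\,\frac{\varepsilon+N^{-1}}{\delta}\,\EE\int_0^T\|\nabla_Nh_t^N\|\,dt .
$$
Taking $\delta$ of order $(\varepsilon+N^{-1})^{2/3}$ proves the first bound. The bound for $\cS(g)$ follows in the same way from $|\langle k,Jw\rangle|\le C\|k\|_{-1}\|\nabla w\|$.

For $w=\cS(f)-\cS(g)$, the chain rule and the monotonicity of $D\sigma$ give
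$$
\tfrac12\|w_t\|_\HH^2\le\int_0^t\langle f-g,Jw\rangle ds\le\Psi_\varepsilon(\cS(f))+\Psi_\varepsilon(\cS(g)).
$$
This proves (\ref{Scont}).
\end{proof}

\subsection{Estimates of relative entropy}

Let $X_N\subset\RR^{\Gamma_N}$ be the Euclidean space of functions of mean zero, and let $\pi_N=Z_N^{-1}e^{-H_N(\phi)}d\phi$ be the Gibbs measure on $X_N$. We identify $h\in\HH_N$ with $\phi\in X_N$ through $\phi(x)=Nh(x/N)$. Without control, (\ref{sde}) is reversible with respect to $\pi_N$.

We use two standard facts about the relative entropy $\Ent(\cdot|\cdot)$. It does not increase under measurable maps. Also, if $B$ is a Brownian motion, $Y$ is measurable at the initial time and $\beta$ is progressively measurable, then
\begin{equation}\label{girs}
\Ent\Big({\rm Law}\big(Y,B+{\textstyle\int_0^\cdot}\beta\,dr\big)\,\Big|\,{\rm Law}(Y,B)\Big)\le\frac12\EE\int|\beta|^2dr .
\end{equation}
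This consequence of Girsanov's theorem is \cite[Proposition 1]{Le}, applied conditionally on $Y$.

We have not assumed that the initial law has finite entropy. The next lemma shows that the required bound holds after any positive time.

\begin{lemma}\label{l-ent}
Let $t_0\in(0,T)$. For large $N$, the law of $(h_t^N)_{t\in[t_0,T]}$ has relative entropy at most $C_{t_0}N^d$ with respect to the law of the stationary uncontrolled process.
\end{lemma}

\begin{proof}
The constants here may depend on $t_0$. By (\ref{energy}) there is $s_N\in(0,t_0/2)$ with $\EE\|\nabla_N^Ah^N_{s_N}\|_{L^p}^p\le C$. Let $\phi_r\in X_N$ correspond to $h^N$ at time $s_N+rN^{-2-2m}$. Then
$$
d\phi_r=K^{1/2}\big(\alpha_r-K^{1/2}\partial H_N(\phi_r)\big)dr+\sqrt2K^{1/2}dB_r ,
$$
where $B$ is a standard Brownian motion in $X_N$, and $\alpha$ is the vector of cell values of $N^{-1-m}P_Nf^N$. In particular $\int|\alpha_r|^2dr\le R^2N^d$.

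The matrices $K$ are uniformly bounded. So $({\bf A2})$ and (\ref{Vgrowth}) give ${\rm tr}(K\partial^2H_N)\le C(H_N+CN^d)$. By It\^o's formula, the drift of $H_N(\phi_r)$ is at most
$$
-\tfrac12|K^{1/2}\partial H_N|^2+\tfrac12|\alpha_r|^2+C(H_N+CN^d).
$$
Since $H_N\ge-CN^d$ and $\EE H_N(\phi_0)\le CN^d$, localization and Gronwall's lemma yield
$$
\EE H_N(\phi_1)+\EE\int_0^1|K^{1/2}\partial H_N(\phi_r)|^2dr\le CN^d .
$$

By (\ref{girs}), the law of $\phi_1$ has relative entropy at most $CN^d$ with respect to the law of $\phi_0+\sqrt2K^{1/2}B_1$. The determinant of $K$ on $X_N$ is at least one, since the product of the nonzero eigenvalues of a non-negative definite integer matrix is a positive integer. Hence the second law has a density bounded by one. It follows that the density $\rho$ of $\phi_1$ satisfies $\int\rho\log\rho\le CN^d$.

Using the increments of $\phi$ along a spanning tree of $\Gamma_N$ as coordinates, we see from (\ref{Vgrowth}) that $Z_N\le e^{CN^d}$. Therefore
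$$
\Ent({\rm Law}(\phi_1)\,|\,\pi_N)=\int\rho\log\rho+\EE H_N(\phi_1)+\log Z_N\le CN^d .
$$

After time $r=1$, the path is the image of $\phi_1$ and of the increments of $B+2^{-1/2}\int\alpha\,dr$ under the solution map of the uncontrolled equation. By (\ref{girs}) and the chain rule for entropy, its relative entropy with respect to the stationary process is at most $CN^d+R^2N^d/4$. For large $N$ we have $s_N+N^{-2-2m}<t_0$, and the lemma follows.
\end{proof}

Let $\eta_t^N\in\mathcal X$ be the periodic gradient field $\eta_t^N(x)=\nabla_Nh_t^N(x/N)$.

\begin{lemma}\label{l-local}
Let $0<t_0<t_1\le T$, let $Q\subset\TT^d$ be a cube, and let $\varphi\in\mathscr D$. Then for large $N$,
$$
\EE\Big|\int_{t_0}^{t_1}\!\!\int_Q(\partial_0\varphi-\varphi b_0)(\tau_{\lfloor N\theta\rfloor}\eta_t^N)\,d\theta dt\Big|\le C_{t_0,\varphi}N^{-1}.
$$
\end{lemma}

\begin{proof}
Let $q_x\in[0,1]$ be the fraction of the cell at $x$ that lies in $Q$, and put $\varphi_x(\phi)=\varphi(\tau_x\nabla\phi)$. For large $N$ the inner integral equals $N^{-d}U$, where
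$$
U=\sum_{x\in\Gamma_N}q_x\big(\partial_x\varphi_x-\varphi_x\,\partial_xH_N\big)
$$
is a bounded function on $X_N$. Here functions on $X_N$ are extended to $\RR^{\Gamma_N}$ so as to be invariant under addition of constants.

Let $g\in C_c^\infty(X_N)$ with $\int g^2d\pi_N=1$. Integration by parts gives
$$
\pm N\int Ug^2d\pi_N=\mp2N\int g\sum_xq_x\varphi_x\,\partial_xg\,d\pi_N\le N^2\int|\partial g|^2d\pi_N+N^d\|\varphi\|_\infty^2 .
$$
In macroscopic time, the Dirichlet form of the uncontrolled process is $N^{2+2m}\int|K^{1/2}\partial g|^2d\pi_N$. By the first inequality in (\ref{J1}), it is at least $N^2\int|\partial g|^2d\pi_N$. The Feynman-Kac formula and the spectral theorem therefore give, for the stationary process,
$$
\EE_{\pi_N}\exp\Big(\pm N\int_{t_0}^{t_1}U\,dt\Big)\le\exp\big(TN^d\|\varphi\|_\infty^2\big).
$$
We combine this with Lemma \ref{l-ent} through the entropy inequality $\int Yd\mu\le\Ent(\mu|\mu')+\log\int e^Yd\mu'$. The result is
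$$
N\,\EE\Big|\int_{t_0}^{t_1}U\,dt\Big|\le C_{t_0}N^d+TN^d\|\varphi\|_\infty^2+\log2 .
$$
Dividing by $N^{d+1}$ completes the proof.
\end{proof}

\subsection{The frozen tilt and the averaged inequality}

For $\xi,\xi'$ in a bounded set, Hypothesis \ref{hyp} gives
\begin{equation}\label{Gprop}
\begin{gathered}
G_\xi(\zeta)\ge-C,\\
|G_\xi(\zeta)-G_{\xi'}(\zeta)|\le C\big(|\xi-\xi'|+|D\sigma(\xi)-D\sigma(\xi')|\big)(1+|\zeta|^p).
\end{gathered}
\end{equation}
Because of the lower bound, we shall not need uniform integrability of $|\nabla_N^Ah^N|^p$. We begin with one block on which $\xi$ is frozen. Write $Y^-=\max(-Y,0)$.

\begin{proposition}\label{p-block}
Let $0<t_0<t_1\le T$, let $Q\subset\TT^d$ be a cube, and let $\xi\in\RR^d$. Then
$$
\lim_{N\to\infty}\EE\Big[\Big(\int_{t_0}^{t_1}\!\!\int_QG_\xi(\nabla_N^Ah_t^N)\,d\theta dt\Big)^-\Big]=0 .
$$
\end{proposition}

\begin{proof}
Let $\Omega_N$ be the event that the integral is negative. Define a finite measure $\nu_N$ on $\mathcal X$ by
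$$
\int\Psi\,d\nu_N=\EE\Big[{\bf 1}_{\Omega_N}\int_{t_0}^{t_1}\!\!\int_Q\Psi(\tau_{\lfloor N\theta\rfloor}\eta_t^N)\,d\theta dt\Big].
$$
The expectation in the statement equals $-\int G_\xi(\eta_0)d\nu_N$.

The mass of $\nu_N$ is at most $T$, and (\ref{energy}) gives $\int|\eta(y)|^pd\nu_N\le C$ for all $y$. Thus every subsequence has a further subsequence that converges weakly to a finite measure $\nu$ with $\int|\eta(0)|^pd\nu\le C$. This measure is shift invariant, because the volume of $Q\triangle(Q+e_i/N)$ tends to zero. It satisfies (\ref{ibp}) by Lemma \ref{l-local}. Hence $\nu$ is zero or a positive multiple of an element of $\mathscr G$.

Since $G_\xi$ is continuous and bounded below, Theorem \ref{th1}(ii) gives, along this subsequence,
$$
\liminf\int G_\xi(\eta_0)\,d\nu_N\ge\int G_\xi(\eta_0)\,d\nu\ge0 .
$$
This proves the claim.
\end{proof}

\begin{proposition}\label{p-av}
For every continuous $\xi:[0,T]\times\TT^d\to\RR^d$,
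$$
\lim_{N\to\infty}\EE\sup_{t\le T}\Big(-\int_0^t\!\!\int_{\TT^d}G_{\xi(s,\theta)}(\nabla_N^Ah_s^N)\,d\theta ds\Big)=0 .
$$
\end{proposition}

\begin{proof}
The supremum is non-negative, as the value at $t=0$ shows. Let $1/\delta$ be an integer. Divide $[0,T]$ into intervals of length $T\delta$ and $\TT^d$ into cubes of side $\delta$. On each of the resulting blocks, replace $\xi$ by its value at one point of the block. By (\ref{Gprop}), (\ref{energy}) and the uniform continuity of $\xi$ and $D\sigma(\xi)$, this changes the expectation by at most a number $\varpi(\delta)$ that is independent of $N$ and tends to zero with $\delta$.

By the lower bound in (\ref{Gprop}), the first time interval and the interval containing $t$ contribute at most $C\delta$. The other blocks contribute at most the sum of the negative parts of their integrals. Their number does not depend on $N$, so Proposition \ref{p-block} shows that the upper limit in $N$ is at most $\varpi(\delta)+C\delta$. Now let $\delta\to0$.
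\end{proof}

\subsection{Proof of Theorem \ref{th2}}

We compare $h^N$ first with the solution for a deterministic control, and then pass to $\cS(f^N)$.

\medskip
{\bf Step 1.} Fix a deterministic $g\in\cB_R$ and let $h=\cS(g)$. Let $v$, $a$ and $g^n$ be the Fej\'er means of order $n$, in the space variable, of $h$, $D\sigma(\nabla h)$ and $g$. They take values in a finite dimensional space of trigonometric polynomials. Testing (\ref{aveq}) with Fourier modes shows that $v$ is absolutely continuous in time and
\begin{equation}\label{veq}
J^2\partial_tv=\dv a+Jg^n .
\end{equation}
In particular, $\nabla v$ is continuous on $[0,T]\times\TT^d$.

As $n\to\infty$ we have $\nabla v\to\nabla h$ in $L^p([0,T]\times\TT^d)$. By (\ref{sgrowth}), both $a$ and $D\sigma(\nabla v)$ then converge to $D\sigma(\nabla h)$ in $L^{p'}([0,T]\times\TT^d)$. The range of $h$ is compact in $\HH$, so $v\to h$ in $C([0,T];\HH)$. Thus, with norms taken over $[0,T]\times\TT^d$,
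$$
\varrho_n:=\sup_{t\le T}\|v_t-h_t\|_\HH+\|a-D\sigma(\nabla v)\|_{L^{p'}}+\|g^n-g\|_{L^2}\to0 .
$$

Now fix $n$. As $N\to\infty$, $P_Nv\to v$ and $\nabla_N^AP_Nv\to\nabla v$ uniformly. By (\ref{veq}) and Lemma \ref{l-J},
\begin{equation}\label{resid}
r^N:=J_N^2P_N\partial_tv-\dv_Na-Jg^n\to0\qquad\text{in }L^{p'}(0,T;L^2).
\end{equation}
Put $w=h^N-P_Nv$. Fej\'er means do not increase the norms of $\HH$ and $L^p$. Hence Lemma \ref{l-apriori} gives
\begin{equation}\label{wbound}
\limsup_{N\to\infty}\EE\Big(\sup_{t\le T}\|w_t\|_\HH^2+\int_0^T\|\nabla_Nw_t\|_{L^p}^pdt\Big)\le C,
\end{equation}
with $C$ independent of $n$.

We apply It\^o's formula and bound the correction $1-N^{-d}$ by $1$. This yields
\begin{equation}\label{ito}
\tfrac12\|J_Nw_t\|^2\le\tfrac12\|J_Nw_0\|^2+I_1(t)+I_2(t)+I_3(t)+I_4(t),
\end{equation}
where
\begin{align*}
I_1(t)&=-\int_0^t\!\!\int_{\TT^d}\big[DV(\nabla_N^Ah^N)\cdot\nabla_N^Aw-D\sigma(\nabla v)\cdot\nabla_Nw-1\big]d\theta ds,\\
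I_2(t)&=\int_0^t\!\!\int_{\TT^d}\big(a-D\sigma(\nabla v)\big)\cdot\nabla_Nw\,d\theta ds-\int_0^t\langle r^N,w\rangle ds,\\
I_3(t)&=\int_0^t\big[\langle f^N,J_Nw\rangle-\langle g^n,Jw\rangle\big]ds,\\
I_4(t)&=\sqrt2N^{-d/2}\int_0^t\langle J_Nw,dW_s\rangle .
\end{align*}

\medskip
{\bf Step 2.} We estimate the terms of (\ref{ito}) as $N\to\infty$. By (\ref{J1}) and the assumption on the initial values, $\limsup_N\EE\|J_Nw_0\|^2\le C\varrho_n^2$.

The bracket in $I_1$ differs from $G_{\nabla v}(\nabla_N^Ah^N)$ by at most
$$
C_n\|\nabla_N^AP_Nv-\nabla v\|_\infty\big(1+|\nabla_N^Ah^N|^{p-1}\big).
$$
So (\ref{energy}) and Proposition \ref{p-av}, with $\xi=\nabla v$, give $\EE\sup_tI_1(t)\to0$.

By H\"older's inequality, (\ref{resid}), (\ref{wbound}) and the first inequality in (\ref{J1}),
$$
\limsup_{N\to\infty}\EE\sup_{t\le T}|I_2(t)|\le C\varrho_n.
$$
By the Burkholder-Davis-Gundy inequality and (\ref{wbound}), $\EE\sup_t|I_4(t)|\to0$.

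The integrand of $I_3$ equals
$$
\langle f^N-g,J(h^N-h)\rangle+\langle f^N-g,J(h-P_Nv)\rangle+\langle g-g^n,Jw\rangle+\langle f^N,(J_N-J)w\rangle .
$$
By (\ref{J1}) and (\ref{wbound}), the last three terms have norm at most $C\varrho_n+o(1)$ in $L^1(\Omega\times[0,T])$. The first term contributes at most
$$
\Theta_N(g):=\sup_{t\le T}\Big|\int_0^t\langle f^N-g,J(h^N-\cS(g))\rangle ds\Big| .
$$

We insert these bounds in (\ref{ito}), use $\|h^N-h\|_\HH\le C\|J_Nw\|+\|P_Nv-h\|_\HH$, and let $N\to\infty$ and then $n\to\infty$. We obtain a constant $C_0$, independent of $g$, such that
\begin{equation}\label{compare}
\EE\mathcal R_N(g)\to0,\qquad
\mathcal R_N(g):=\Big(\sup_{t\le T}\|h_t^N-\cS(g)_t\|_\HH^2-C_0\Theta_N(g)\Big)^+ .
\end{equation}
For $f^N=g=0$ we have $\Theta_N=0$, so (\ref{compare}) is already the hydrodynamic limit.

\medskip
{\bf Step 3.} Fix $\varepsilon\in(0,1]$. Choose $g_1,\dots,g_M\in\cB_R$ such that every $f\in\cB_R$ satisfies $[f-g_i]\le\varepsilon$ for some $i$. On the event $\{[f^N-g_i]\le\varepsilon\}$, Lemma \ref{l-weak} gives
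$$
\Theta_N(g_i)\le\Psi_\varepsilon(h^N)+C\varepsilon^{1/3},\qquad\sup_{t\le T}\|\cS(f^N)_t-\cS(g_i)_t\|_\HH^2\le C\varepsilon^{1/3}.
$$
These events cover $\Omega$. Therefore, almost surely,
$$
\sup_{t\le T}\|h_t^N-\cS(f^N)_t\|_\HH^2\le C\Psi_\varepsilon(h^N)+C\varepsilon^{1/3}+2\sum_{i=1}^M\mathcal R_N(g_i).
$$
By Lemma \ref{l-weak} and (\ref{compare}), the expectation of the right side has upper limit at most $C\varepsilon^{1/3}$. Since $\varepsilon$ is arbitrary, the theorem follows. \hfill$\Box$

\subsection{Proof of Theorem \ref{th3}}

We use the weak convergence criterion of Budhiraja and Dupuis \cite[Theorem 4.4]{BD}; see \cite{BDM} for cylindrical noise. Give $\cB_R$ its weak topology. Let $\mathcal G^N$ be measurable maps from Wiener paths to a Polish space, and let $\mathcal G^0$ be a measurable map from $L^2(0,T;L_0^2)$ to the same space. Suppose that for every $R$:
\begin{enumerate}
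\item[(a)] $\mathcal G^0(\cB_R)$ is compact;
\item[(b)] if predictable $\cB_R$-valued $k^N$ converge in law to $k$, then $\mathcal G^N(W+N^{d/2}\int_0^\cdot k^Nds)$ converges in law to $\mathcal G^0(k)$.
\end{enumerate}
The criterion states that $\mathcal G^N(W)$ then satisfies the large deviation principle with speed $N^d$ and good rate function $\inf\{\frac12\int_0^T\|k\|^2dt:\mathcal G^0(k)=h\}$.

Let $\mathcal G^N$ be the solution map of the uncontrolled equation (\ref{sde}), with values in $C([0,T];\HH)$, and let $\mathcal G^0(k)=\cS(\sqrt2k)$. By (\ref{Scont}), $\mathcal G^0$ is continuous on the compact space $\cB_R$. This gives (a).

By Girsanov's theorem and pathwise uniqueness, the process in (b) is the solution of (\ref{sde}) with $f^N=\sqrt2k^N$. By Theorem \ref{th2}, its distance from $\mathcal G^0(k^N)$ tends to zero in probability. By continuity, $\mathcal G^0(k^N)$ converges in law to $\mathcal G^0(k)$. This gives (b).

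Finally, if $h=\cS(f)$, then $f=J\big(\partial_th-(-\Delta)^m\dv D\sigma(\nabla h)\big)$. So the rate function is $I$. \hfill$\Box$

\section{Application to examples}

In the first two examples $A=\{0\}$ and $V(\zeta)=\sum_{i=1}^dU(\zeta_i)$, so that
$$
H_N(\phi)=\sum_{x\in\Gamma_N}\sum_{i=1}^dU\big(\phi(x+e_i)-\phi(x)\big).
$$
Hypothesis \ref{hyp} then holds as soon as $U\in C^2(\RR)$ and
\begin{equation}\label{U}
sU'(s)\ge c|s|^p-C,\qquad|U'(s)|\le C(1+|s|^{p-1}),\qquad|U''(s)|\le C(1+|s|^p).
\end{equation}

\subsection{Multi-well potentials}

Every non-constant polynomial of even degree with positive leading coefficient satisfies (\ref{U}), with $p$ equal to its degree. An example is the double well $\beta(s^2-1)^2$, for any $\beta>0$.

Condition (\ref{U}) also holds, with $p=2$, for $U=U_0+U_1$ with $U_0,U_1\in C^2(\RR)$, $0<c\le U_0''\le C$, and $U_1'$ and $U_1''$ bounded. An example is $s^2/2+b\cos s$, for any $b\in\RR$.

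\begin{theorem}
For each of these potentials, every $d\ge1$ and $m\in\{0,1\}$, the conclusions of Theorems \ref{th2} and \ref{th3} hold.
\end{theorem}

\begin{Rem}
The case $U_1=0$ contains the potentials of \cite{FN,FS,N1}. The high temperature regime of \cite{CD,DNV} restricts the size of $U_1$. No such restriction is needed here.
\end{Rem}

\subsection{Mixtures of Gaussian weights}

Let $\mu$ be a probability measure with compact support in $(0,\infty)$, and let
\begin{equation}\label{mix}
U(s)=-\log\int e^{-\kappa s^2/2}\mu(d\kappa).
\end{equation}
These potentials were studied in \cite{BK,BS}. Let $\mu_s$ be the probability measure proportional to $e^{-\kappa s^2/2}\mu(d\kappa)$. Then
$$
U'(s)=s\int\kappa\,d\mu_s,\qquad U''(s)=\int\kappa\,d\mu_s-s^2\,{\rm Var}_{\mu_s}(\kappa).
$$
Hence (\ref{U}) holds with $p=2$, and we obtain the following result.

\begin{theorem}
For every potential of the form (\ref{mix}), every $d\ge1$ and $m\in\{0,1\}$, the conclusions of Theorems \ref{th2} and \ref{th3} hold.
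\end{theorem}

\begin{Rem}
For $d=2$ and suitable measures $\mu$ with two atoms, there are two distinct ergodic gradient Gibbs measures of zero tilt \cite{BK}. The macroscopic evolution is nevertheless deterministic and determined by the initial profile. Identity (\ref{stress}) gives the reason: all phases with the same tilt carry the same mean current.
\end{Rem}

\subsection{Many-body interactions}

Let $A$ be any finite set containing $0$, and let $p\ge2$. Consider $V(\zeta)=|\zeta|^p+V_1(\zeta)$, where $V_1\in C^2(\mathcal Z)$ satisfies
$$
|DV_1(\zeta)|=o(|\zeta|^{p-1})\ \text{ as }|\zeta|\to\infty,\qquad|D^2V_1(\zeta)|\le C(1+|\zeta|^p).
$$
Then $DV(\zeta)\cdot\zeta=(p+o(1))|\zeta|^p$, so Hypothesis \ref{hyp} holds and Theorems \ref{th2} and \ref{th3} apply. In particular, the interaction may be prescribed as an arbitrary smooth function on any bounded set of local configurations.

\end{document}
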